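\documentclass[a4paper,11pt]{article}
\usepackage[margin=2.7cm]{geometry}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand*{\Ot}{\widetilde{O}}
\newcommand*{\Lay}{\mathcal{L}}
\newcommand*{\head}[1]{\medskip\noindent\textbf{\textsf{#1}}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\ecc}{ecc}
\DeclareMathOperator{\bad}{bad}
\DeclareMathOperator{\In}{In}
\DeclareMathOperator{\Out}{Out}

\title{Near-Optimal Fault-Tolerant Diameter Oracles\\ for Few and for Many Failures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
An \emph{$f$-edge fault-tolerant diameter oracle} ($f$-FDO) estimates the diameter of a graph after any $f$ of its edges have failed. Bilò, Cohen, Friedrich, and Schirneck [MFCS 2021] asked how much space this requires for a given stretch. For weighted undirected graphs, we determine the optimal exponent of the space for all stretches in $(1,2)$ and $(2,3)$, or show that fast queries are impossible. We do so both for constant $f$ and for polylogarithmic $f=\omega(\log n)$. The two answers differ.

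For all constants $f$ and $\varepsilon,\delta>0$, we give $f$-FDOs with polylogarithmic query time that have stretch $1+\varepsilon$ and space $O(n^{2+\delta})$, or stretch $2+\varepsilon$ and space $O(n^{1+\delta})$. Earlier oracles for general graphs did not get below stretch $2$, and their stretch in almost linear space was unbounded.

For arbitrary $f$, we give a \emph{distance} oracle with stretch $1+\varepsilon$ under $f$ edge and vertex failures. It takes $\Ot(fn^2/\varepsilon^2)$ space and has query time $\Ot(f^6/\varepsilon^2)$. All previous oracles with this stretch and sublinear query time depend exponentially on $f$. It yields an $f$-FDO with stretch $2+\varepsilon$ and the same bounds.

We complement this with lower bounds. For $f=\omega(\log n)$, any constant stretch below $3$ requires $\Omega(n^2)$ bits. Under the Orthogonal Vectors Hypothesis, polynomial preprocessing and truly sublinear query time exclude any constant stretch below $2$ for such $f$, and they exclude exact answers already for a large constant $f$.
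\end{abstract}

\section{Introduction}

The diameter of a network bounds the delay between any two of its nodes. When some links go down, one would like to know the new bound without inspecting the whole network. An \emph{$f$-edge fault-tolerant diameter oracle} ($f$-FDO) for a graph $G$ is a data structure for this task. It receives a set $F$ of at most $f$ edges, and it has \emph{stretch} $\sigma$ if its answer lies between $\diam(G-F)$ and $\sigma\cdot\diam(G-F)$. An \emph{$f$-distance sensitivity oracle} ($f$-DSO) additionally receives two vertices and estimates their distance in $G-F$. Throughout, $G$ is undirected and has $n$ vertices, $m$ edges, and polynomially bounded positive integer weights.

Diameter oracles for multiple failures were introduced by Bilò, Cohen, Friedrich, and Schirneck~\cite{BCFS21}, who asked for their minimum size as a function of the stretch. They achieved stretch $f+2$ in space\footnote{The $\Ot$-notation hides factors polylogarithmic in $n/\varepsilon$. When $f$, $\varepsilon$, and $\delta$ are declared to be constants, the hidden factors and their exponents may depend on them.} $\Ot(fn)$, and exact answers in almost quadratic space for unweighted graphs of very small diameter. They also proved that stretch below $2$ requires $\Omega(m)$ bits, and that any finite stretch requires $\Omega(n)$ bits, already for one failure. We split their problem into four questions. Table~\ref{tab:results} summarizes the answers.

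\begin{table}[ht]
\centering
\begin{tabular}{ccc}
\hline
stretch & constant $f$ & polylogarithmic $f=\omega(\log n)$\\
\hline
$\sigma=1$ & no oracle & no oracle\\
$1<\sigma<2$ & $2$ & no oracle\\
$2<\sigma<3$ & $1$ & $2$\\
\hline
\end{tabular}
\caption{The infimum of all $a$ such that space $O(n^a)$ suffices for an $f$-FDO with constant stretch $\sigma$ and polylogarithmic query time. The preprocessing time must be a polynomial whose degree does not depend on $f$. The entries ``no oracle'' assume the Orthogonal Vectors Hypothesis, and the one on the left refers to sufficiently large constants $f$.}
\label{tab:results}
\end{table}

\head{Question 1 - stretch below 2.}
Can the diameter of a general graph be approximated arbitrarily well under multiple failures? The known approach~\cite{BCCFKS23} queries an $f$-DSO on the endpoints of the failing edges and adds $\diam(G)$. This loses a factor $2$ even if the DSO is exact, because the farthest pair need not lie near the failures. We show how to locate an almost farthest pair among all $n^2$ pairs.

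\begin{theorem}\label{thm:quadratic}
For all constants $f\ge1$ and $\varepsilon,\delta>0$, there is a randomized $f$-FDO with stretch $1+\varepsilon$, space $O(n^{2+\delta})$, and query time $\Ot(1)$. With high probability, it answers all queries correctly. The preprocessing time is a polynomial whose degree is an absolute constant.
\end{theorem}

The proof works for the largest distance within any prescribed set of pairs. It therefore also lowers the stretch for the $ST$-diameter from $4$~\cite{BCCFKS23} to $1+\varepsilon$.

\head{Question 2 - the best stretch in almost linear space.}
The results of~\cite{BCFS21} place this value between $2$ and $f+2$. We show that the lower end is the truth.

\begin{theorem}\label{thm:linear}
For all constants $f\ge1$ and $\varepsilon,\delta>0$, there is a randomized $f$-FDO with stretch $2+\varepsilon$, space $O(n^{1+\delta})$, and query time $\Ot(1)$. Correctness and preprocessing time are as in Theorem~\ref{thm:quadratic}.
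\end{theorem}

\head{Question 3 - exact answers.}
Can the exact oracle of~\cite{BCFS21} be extended to all graphs? Under the Orthogonal Vectors Hypothesis (OVH), it cannot.

\begin{theorem}\label{thm:exact}
Assume OVH. For all $c,\delta>0$ there is a constant $f$ such that no exact $f$-FDO has preprocessing time $O(n^c)$ and query time $O(n^{1-\delta})$.
\end{theorem}

\head{Question 4 - many failures.}
The factors hidden in Theorems~\ref{thm:quadratic} and~\ref{thm:linear} grow very fast with $f$. Which stretch is possible with a \emph{polynomial} dependence on $f$? This was open even for the distance of a single pair. The known $f$-DSOs with stretch $1+\varepsilon$ and sublinear query time are exponential in $f$~\cite{CCFK17,DGR21,DR22,DG24}. Recent oracles that are polynomial in $f$ have a large constant stretch and a query time polynomial in $n$~\cite{HLRS26,Long26}. We obtain stretch $1+\varepsilon$, and we also allow vertices to fail.

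\begin{theorem}\label{thm:dso}
For every $f\ge1$ and $0<\varepsilon\le1$, there is a randomized $f$-DSO for edge and vertex failures with stretch $1+\varepsilon$, space $\Ot(fn^2/\varepsilon^2)$, query time $\Ot(f^6/\varepsilon^2)$, and preprocessing time polynomial in $n$, $f$, and $1/\varepsilon$. It never underestimates, and each answer meets the stretch bound with high probability.
\end{theorem}

Quadratic space is necessary for this stretch even without failures~\cite{TZ05}. Taking the minimum over $O(f)$ independent copies makes all $n^{O(f)}$ possible answers correct simultaneously.

\begin{corollary}\label{cor:many}
For every $f\ge1$ and $0<\varepsilon\le1$, there is an $f$-FDO with stretch $2+\varepsilon$ and the other guarantees of Theorem~\ref{thm:dso}.
\end{corollary}

The corollary has the stretch of Theorem~\ref{thm:linear} and the space of Theorem~\ref{thm:quadratic}. Both losses are unavoidable once $f$ is a large multiple of $\log n$.

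\begin{theorem}\label{thm:lower}
For all $c>0$ and $0<\delta<1$ there is a constant $C$ such that the following holds for $f\ge C\log n$.
\begin{enumerate}
\item[(a)] Every $f$-FDO with stretch $3-\delta$ takes $\Omega(n^2)$ bits on some $n$-vertex graph.
\item[(b)] Under OVH, no $f$-FDO with stretch $2-\delta$ has preprocessing time $O(n^c)$ and query time $O(n^{1-\delta})$.
\end{enumerate}
\end{theorem}

We do not settle stretch exactly $2$, stretch at least $3$ for many failures, or directed graphs. We have not optimized the preprocessing times.

\subsection{Related Work}

\head{Diameter oracles.}
Henzinger et al.~\cite{HLNV17} initiated the subject for one failure; see also Hiken et al.~\cite{HKNV26}. The work closest to Theorems~\ref{thm:quadratic} and~\ref{thm:linear}, besides~\cite{BCFS21}, is by Bilò et al.~\cite{BCCFKS23}. They turn an $f$-DSO with stretch $\sigma$ into an $f$-FDO with stretch $1+\sigma$, or $2+2\sigma$ if the DSO has a fixed source. Corollary~\ref{cor:many} uses their first reduction. Under many \emph{vertex} failures, it is conditionally hard even to decide whether the diameter is finite~\cite{LS22,JPP25}. Theorem~\ref{thm:lower}(b) is a reduction of the same kind.

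\head{Distance sensitivity oracles.}
Chechik, Cohen, Fiat, and Kaplan~\cite{CCFK17} obtained stretch $1+\varepsilon$ under edge failures with space $\Ot(fn^2)\cdot O(\log n/\varepsilon)^f$. Duan, Gu, and Ren~\cite{DGR21} handled vertex failures with space $n^{2+1/c}(\log n/\varepsilon)^{O(f)}$ for any constant $c$. The exact oracles of Duan and Ren~\cite{DR22} and Dey and Gupta~\cite{DG24} have query time at least exponential in $f$. That of van den Brand and Saranurak~\cite{BS19} has query time at least linear in $n$. With space $\mathrm{poly}(f)\cdot\Ot(n^{1+1/k})$, Chechik et al.~\cite{CLPR12} achieve stretch $O(fk)$. In such space and with query time $\Ot(f^5n^{1/k})$, Haeupler et al.~\cite{HLRS26} achieve stretch $O(k^4)$ for edge failures, and Long~\cite{Long26} achieves $O(k^6)$ for vertex failures. Das and Gupta~\cite{DG26} treat a single source and two failures.

\head{Origins of the techniques.}
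Section~\ref{sec:few} reconnects the pieces of low-diameter trees as in~\cite{CLPR12} and uses range searching on a tree order as in~\cite{DP20}. Its random colors play the role of the random subgraphs of Weimann and Yuster~\cite{WY13}. The new step is to describe each pair of vertices by a constant-size signature that determines its approximate distance after the failures.

Section~\ref{sec:many} uses the principle that failures cut off only a small part of a well-connected set~\cite{PT07,HLRS26,Long26}. It also uses exponential prices~\cite{AAP93}, shortcuts along a separator hierarchy~\cite{Coh96}, sampling from fractional cuts as in~\cite{Long26}, and truncated power series~\cite{San05,BS19}. The new step is a set of shortcuts that may \emph{keep} their outdated weights after the failures, once a few vertices are removed.

\section{Preliminaries}\label{sec:prelims}

The graph $G=(V,E)$ is connected and has weights $w\colon E\to\{1,\dots,W\}$ with $W=n^{O(1)}$. We write $w(P)$ for the weight of a path, $d_H$ for the distance in a graph $H$, and $d(s,t,F)$ for $d_{G-F}(s,t)$. The set of endpoints of an edge set $F$ is $V(F)$. The eccentricity $\ecc(s,H)=\max_t d_H(s,t)$ satisfies $\ecc(s,H)\le\diam(H)\le2\ecc(s,H)$.

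A \emph{scale} is a number $L=2^i$ with $0\le i\le\lceil\log(nW)\rceil$, where $\log$ is binary. Space is counted in words of $O(\log n)$ bits, and preprocessing times are expected values. \emph{With high probability} (w.h.p.) means with probability $1-n^{-\Omega(1)}$; the exponent can be made any constant. It suffices to prove our stretch bounds with $O(\varepsilon)$ in place of $\varepsilon$, for $\varepsilon\le1/4$ and $\delta\le1$.

\subsection{Known Tools}

We use two kinds of low-diameter partitions. The first is a strong sparse partition with a shortest-path tree in each part.

\begin{lemma}[\cite{Fil20}, see also \cite{MPVX15}]\label{lem:sparse}
For every $\eta>0$, one can compute in polynomial time a spanning forest of $G$ whose trees have diameter at most $\eta$ such that, for some $r=\Omega(\eta/\log n)$, every ball of radius $r$ in $G$ meets $O(\log n)$ trees.
\end{lemma}

\begin{lemma}[\cite{Bar96,MN07}]\label{lem:padded}
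Given an $N$-vertex graph with positive edge lengths, one can sample in polynomial time a partition of its vertices as follows. Any two vertices in the same part have distance at most $1$ in the graph. Every fixed ball of radius $\rho$ meets more than one part with probability $O(\rho\log N)$.
\end{lemma}

\begin{lemma}[Baswana, Choudhary, and Roditty~\cite{BCR18}]\label{lem:bcr}
Given a digraph, a source, and an integer $k$, one can compute in time $2^k$ times a polynomial a subgraph of maximum in-degree $2^k$ with the following property. After deleting any set of at most $k$ arcs, the source reaches the same vertices in the subgraph as in the digraph.
\end{lemma}

The next two lemmas are standard, and we prove them in Appendix~\ref{app:proofs} in the form we need. The first follows~\cite{San05,BS19}.

\begin{lemma}\label{lem:algebra}
Let $D$ be a digraph with $O(n)$ vertices and positive integer weights, and let $K\ge1$. One can build in time polynomial in $n$ and $K$ a randomized data structure of size $O(Kn^2)$ for the following query. Given disjoint vertex sets $X$ and $U$ of total size $k$, it returns in time $k^{2.5}K\,\mathrm{polylog}(nK)$ an upper bound on $d_{D-X}(a,b)$ for all $a,b\in U$. For each query, w.h.p., all distances that are at most $K$ are reported exactly.
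\end{lemma}

OVH states that for every $\gamma>0$ there is a $C$ such that no randomized $O(N^{2-\gamma})$-time algorithm decides whether two sets of $N$ vectors in $\{0,1\}^{C\log N}$ contain an orthogonal pair. It follows from the Strong Exponential Time Hypothesis~\cite{Wil05}. The passage to data structures is as in~\cite{AV14}.

\begin{lemma}\label{lem:ov}
Assume OVH. For all $c,\delta>0$ there is an integer $C$ for which the following is impossible, even with error probability $1/3$: preprocess a set $A\subseteq\{0,1\}^{C\log n}$ of size at most $n$, where $n$ is a power of two, in time $O(n^c)$, and decide in time $\Ot(n^{1-\delta})$ whether a query vector is orthogonal to a member of $A$.
\end{lemma}

\section{A Constant Number of Edge Failures}\label{sec:few}

In this section, $f$, $\varepsilon$, and $\delta$ are constants and $n$ is sufficiently large. We first express approximate distances as reachability in a digraph with a constant number of layers. We then derive both oracles from this digraph and close with the lower bound for exact answers.

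\subsection{From Distances to Layered Reachability}\label{sec:layers}

Fix a scale $L$ and set
\[
N=\lceil n^{\delta/(3f)}\rceil,\quad c=\Big\lceil\frac{6f(2f+5)}{\delta}\Big\rceil,\quad b=2fc+f+2,\quad \eta=\frac{\varepsilon L}{2b},\quad J=\Big\lceil\frac L\eta\Big\rceil+2b .
\]
Note that $c$, $b$, and $J$ are constants. Take the forest of Lemma~\ref{lem:sparse} and call the vertex sets of its trees \emph{clusters}. A path of weight at most $L$ is covered by $L/r+1$ balls of radius $r$, so it meets at most $h=O(\log^2n)$ clusters.

Give each cluster one of $N$ colors, independently and uniformly. For the analysis, fix beforehand one shortest $s$-$t$-path in $G-F$ for each triple $(s,t,F)$ with $d(s,t,F)\le L$. There are at most $n^{2f+2}$ such paths. A given one meets $c$ or more clusters of a given color with probability at most $(h/N)^c\le N^{-c/2}\le n^{-2f-5}$. So w.h.p., at all scales, \emph{each fixed path meets at most $c$ clusters of each color}. We assume this from now on. It is the only possible source of error in this section.

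For a set $I$ of at most $2f$ colors, call a vertex \emph{marked} if the color of its cluster is in $I$. Let $G_I$ be $G$ without the edges that join two marked vertices. The digraph $\Lay=\Lay(L,I)$ has a \emph{node} $(v,j)$ for each $v\in V$ and each \emph{layer} $j\in\{0,\dots,J\}$. It has three kinds of arcs.
\begin{itemize}
\item \emph{Tree arcs} join $(u,j)$ and $(v,j)$ in both directions, for each forest edge $\{u,v\}$.
\item \emph{Safe arcs} lead from $(u,j)$ to $(v,j')$ if $j'\ge j+1+d_{G_I}(u,v)/\eta$. Here $u=v$ is allowed.
\item \emph{Edge arcs} lead from $(u,j)$ to $(v,j')$ if $e=\{u,v\}\in E$ and $j'\ge j+1+w(e)/\eta$, unless this is already a safe arc.
\end{itemize}
There are $\Ot(N^{2f})=\Ot(n^{2\delta/3})$ choices of $(L,I)$, and we preprocess all of them.

Consider a query $F$. A cluster is \emph{faulty} if it meets $V(F)$ and \emph{clean} otherwise. The \emph{pieces} are the components of the forest after deleting $F$. At each scale, the query uses only the set $I$ of colors of the faulty clusters. Then $G_I$ is a subgraph of $G-F$. Let $\Lay-F$ arise by deleting the tree arcs and edge arcs that stem from edges in $F$. These are at most $k=2f(J+1)^2$ arcs. Define
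\[
\widetilde d_L(s,t,F)=\eta\cdot\big(1+\min\{j \mid (s,0)\text{ reaches }(t,j)\text{ in }\Lay-F\}\big),
\]
where the minimum of the empty set is $\infty$.

\begin{lemma}\label{lem:layers}
We have $\widetilde d_L(s,t,F)\ge d(s,t,F)$. If $d(s,t,F)\le L$, then $\widetilde d_L(s,t,F)\le d(s,t,F)+\varepsilon L$.
\end{lemma}

\begin{proof}
Consider a path from $(s,0)$ to $(t,j)$ in $\Lay-F$ with $a$ non-tree arcs. Such an arc that rises by $i$ layers represents a path of weight at most $(i-1)\eta$ in $G-F$. Each of the at most $a+1$ runs of tree arcs stays in one piece, so its ends have distance at most $\eta$ in $G-F$. The total is at most $(j-a)\eta+(a+1)\eta=(j+1)\eta$.

For the second claim, let $P$ be the fixed path of $(s,t,F)$. Its \emph{stops} are $s$, $t$, and its marked vertices. They lie in at most $2fc+2$ clusters and hence in at most $b$ pieces. The subpath between two consecutive stops is a single edge outside $F$, or each of its edges has an unmarked endpoint and it lies in $G_I$.

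Start in $(s,0)$. Use tree arcs to move to the last stop of $P$ in the current piece. Unless this is $t$, take an arc to the next stop in the lowest possible layer, and repeat. No piece is entered twice, so fewer than $b$ non-tree arcs are used. They replace edge-disjoint subpaths $Q$ of $P$, and each rises by less than $2+w(Q)/\eta$ layers. We arrive in a node $(t,j)$ with $j+1\le w(P)/\eta+2b\le J$, and $2b\eta=\varepsilon L$.
\end{proof}

\subsection{A $(1+\varepsilon)$-approximate $f$-FDO}\label{sec:signatures}

A \emph{block} of $\Lay$ is a set $C\times\{j\}$ for a cluster $C$. We write $B(\alpha)$ for the block of a node $\alpha$, and call a node clean or faulty if its cluster is. A clean end of a reachability question can be replaced by one of constantly many other nodes.

\begin{lemma}\label{lem:ports}
Let node $\alpha$ lie in a lower layer than node $\beta$. One can compute in polynomial time sets $\In(\alpha,\beta)$ and $\Out(\alpha,\beta)$ of at most $2^k$ nodes each, the former in layers below $\beta$ and the latter in layers above $\alpha$, such that the following holds in $\Lay-F$ for every $F$.
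\begin{enumerate}
\item[(i)] If $\beta$ is clean, then $\alpha$ reaches $\beta$ iff it reaches a node of $\In(\alpha,\beta)$.
\item[(ii)] If $\alpha$ is clean, then $\alpha$ reaches $\beta$ iff a node of $\Out(\alpha,\beta)$ reaches $\beta$.
\end{enumerate}
\end{lemma}

\begin{proof}
Contract $B(\beta)$, merge parallel arcs, and apply Lemma~\ref{lem:bcr} with source $\alpha$. Let $\In(\alpha,\beta)$ be the tails of the retained arcs into the contracted block. If $\beta$ is clean, then no arc incident to $B(\beta)$ is deleted and the block is strongly connected. The contraction thus does not affect reachability, and (i) follows. For (ii), reverse all arcs.
\end{proof}

Which case applies depends on $F$, so we prepare for both. The \emph{unfolding} of a pair of nodes $(\alpha,\beta)$ is an ordered tree whose root has the label $(\alpha,\beta)$. If $\alpha$ is not in a lower layer than $\beta$, the root is \emph{final} and has no children. Otherwise, its \emph{in-children} are the unfoldings of $(\alpha,\beta')$ for $\beta'\in\In(\alpha,\beta)$. Its \emph{out-children} are those of $(\alpha',\beta)$ for $\alpha'\in\Out(\alpha,\beta)$. The difference of the layers drops in every step, so the tree has depth at most $J$ and constant size.

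The \emph{shape} of an unfolding consists of the ordered tree, the distinction of in- and out-children, the layers in all labels, and for each final label the information whether its two nodes share a block. There are constantly many shapes. The \emph{signature} of $(\alpha,\beta)$ is the shape together with the list of vertices of $G$ that occur in the labels, position by position. It does not depend on $F$.

Number the vertices in a depth-first order of the forest, so that clusters and subtrees are intervals. Given $F$, cut this order at both ends of each faulty cluster, of each subtree below a failing forest edge, and of each single vertex in $V(F)$. We call the resulting $O(f)$ intervals \emph{cells}. They can be computed in constant time from $O(n)$ stored words. Each cell either lies in one piece of a faulty cluster or meets only clean clusters. Two signatures are \emph{equivalent} for $F$ if they have the same shape and corresponding vertices lie in the same cell.

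\begin{lemma}\label{lem:types}
If $(\alpha,\beta)$ and $(\bar\alpha,\bar\beta)$ have equivalent signatures, then $\alpha$ reaches $\beta$ in $\Lay-F$ iff $\bar\alpha$ reaches $\bar\beta$.
\end{lemma}

\begin{proof}
We use induction on the depth of the shape. Corresponding nodes are both clean or both faulty. If $\alpha$ and $\beta$ are faulty, then $\alpha$ and $\bar\alpha$ lie in the same piece and layer, and so they reach each other. The same holds for $\beta$ and $\bar\beta$, and the claim follows.

Now let one of $\alpha,\beta$ be clean. If the root is final, a path from $\alpha$ to $\beta$ can use only tree arcs. It exists iff the two nodes share a block, which the shape records. If the root is not final, then by Lemma~\ref{lem:ports} the answer is the disjunction of the answers for the in-children if $\beta$ is clean, and for the out-children otherwise. Corresponding children have equivalent signatures.
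\end{proof}

The signatures of one shape are points in a space of constant dimension, and each equivalence class is a product of cells. We store any given $p$ signatures in range trees~\cite{Ben80}, one for each shape, using $\Ot(p)$ space. A constant number of box queries then returns one \emph{representative} of every non-empty class in time $\Ot(1)$.

\begin{lemma}\label{lem:candidates}
For every non-empty set $\mathcal Q$ of pairs of distinct vertices, there is a data structure of size $\Ot((n+|\mathcal Q|)\,n^{2\delta/3})$ that, given $F$, lists $\Ot(1)$ pairs of $\mathcal Q$ in time $\Ot(1)$. One of them has distance at least $(1-2\varepsilon)D$ in $G-F$, where $D=\max_{(s,t)\in\mathcal Q}d(s,t,F)$.
\end{lemma}

\begin{proof}
For every $(L,I)$, store the signatures of $((s,0),(t,j))$ for all $(s,t)\in\mathcal Q$ and all $j$. A query lists the pairs that belong to the representatives, at all scales.

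Let $(s,t)$ attain $D$, and suppose first that $D<\infty$. Take the scale with $D\le L<2D$ and the largest $j$ with $(j+1)\eta<D$. Then $0\le j\le J$, and $(s,0)$ does not reach $(t,j)$ by Lemma~\ref{lem:layers}. By Lemma~\ref{lem:types}, there is a listed pair $(s',t')$ such that $(s',0)$ does not reach $(t',j)$. It reaches no lower copy of $t'$ either, since safe arcs lead from those to $(t',j)$. As $d(s',t',F)\le D\le L$, Lemma~\ref{lem:layers} gives
\[
d(s',t',F)\ \ge\ \widetilde d_L(s',t',F)-\varepsilon L\ \ge\ (j+2)\eta-\varepsilon L\ \ge\ (1-2\varepsilon)D .
\]
If $D=\infty$, take the largest scale and $j=J$. Some listed pair has $\widetilde d_L=\infty$. Its distance exceeds $L\ge nW$ and is thus infinite.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:quadratic}]
Apply Lemma~\ref{lem:candidates} to all pairs. Evaluate the listed pairs with the $f$-DSO of~\cite{CCFK17}, which for constant $f$ and $\varepsilon$ has stretch $1+\varepsilon$, space $\Ot(n^2)$, query time $\Ot(1)$, and preprocessing time $n^{5+o(1)}$. Return the largest estimate divided by $1-2\varepsilon$. The stretch is $1+O(\varepsilon)$. For each $(L,I)$, the preprocessing makes $O(n^2)$ calls to Lemma~\ref{lem:bcr} on digraphs with $O(n)$ nodes.
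\end{proof}

\subsection{A $(2+\varepsilon)$-approximate $f$-FDO in Almost Linear Space}

Fix any vertex $s$. For $\mathcal Q=\{s\}\times(V\setminus\{s\})$, the data structure of Lemma~\ref{lem:candidates} is small enough. It remains to evaluate the listed pairs in the same space.

\begin{lemma}\label{lem:evaluate}
With $\Ot(n)$ space for each $(L,I)$, one can compute $\widetilde d_L(s,t,F)$ for any $t$ and $F$ in time $\Ot(1)$.
\end{lemma}

\begin{proof}
Let $\alpha=(s,0)$, and call a node \emph{alive} if $\alpha$ reaches it in $\Lay-F$. Let $\Lay'$ be the subgraph from Lemma~\ref{lem:bcr} for $\Lay$ and $\alpha$. For every node $\beta=(v,j)$ with $j\ge1$, we store $\In(\alpha,\beta)$ and the non-tree arcs of $\Lay'$ that enter $\beta$, including their kinds. The \emph{record} of $\beta$ consists of $v$, $j$, and the signatures of $(\alpha,\beta')$ for the tails $\beta'$ of these arcs. Two records are equivalent if they have the same layer and the same number of signatures, their vertices $v$ share a cell, and corresponding signatures are equivalent. Records have constant size, and we store them in range trees as above.

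The query determines, layer by layer, which copies of pieces of faulty clusters are alive. In layer $0$, exactly the piece of $s$ is alive. Once the layers below $j$ are done, we can test any node in these layers in constant time. Indeed, a faulty node or a node of layer $0$ is looked up, and for any other node we recurse using Lemma~\ref{lem:ports}(i).

Let $j\ge1$. Call $(v,j)$ an \emph{entry} if one of its stored arcs is not deleted and has an alive tail. By Lemma~\ref{lem:bcr}, the copy of a piece in layer $j$ is alive iff it contains an entry. We claim that it suffices to test one representative of each class of records. If $v\in V(F)$, the record of $(v,j)$ is alone in its class. Otherwise, its representative $(v',j)$ also has $v'\notin V(F)$, so no arc into either node is deleted. By Lemma~\ref{lem:types}, both or neither of them are entries. If $v$ lies in a faulty cluster, then $v'$ is in the same piece. This proves the claim. At the end, we test the $J+1$ copies of $t$.
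\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:linear}]
For each listed pair $(s,t)$, compute $\min_L\widetilde d_L(s,t,F)$. By Lemma~\ref{lem:layers}, this estimates $d(s,t,F)$ with stretch $1+2\varepsilon$. The largest estimate divided by $1-2\varepsilon$ lies between $\ecc(s,G-F)$ and $(1+O(\varepsilon))\ecc(s,G-F)$. We return twice this value. Neither $G$ nor $\Lay$ is needed for a query, so the space is $\Ot(n^{1+2\delta/3})$.
\end{proof}

\subsection{Lower Bound for Exact Oracles}

We use a path with exits of decreasing weight, as in the lower bound for fault-tolerant BFS trees~\cite{PP13}. A second such path compensates for the weight of the chosen exit.

\begin{proof}[Proof of Theorem~\ref{thm:exact}]
Take $C$ and a set $A$ as in Lemma~\ref{lem:ov}, with $n\ge2$. Split the coordinates into $C$ groups of size $\log n$, and identify the bit patterns on a group with $1,\dots,n$. The graph has vertices $h$, $h'$, $z$, and a vertex for each $a\in A$.

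Each group has a gadget with two paths $(x_0,\dots,x_n)$ and $(y_0,\dots,y_n)$ of unit-weight edges, where $x_0=h$, and with vertices $p_1,\dots,p_n$. For $1\le i\le n$, it has edges $\{x_i,y_0\}$ and $\{y_i,p_i\}$ of weight $2(n-i)+1$. Join $p_i$ to $a$ with weight $4n$ if pattern $i$ is not orthogonal to $a$ on this group. Join $z$ to all gadget vertices, including $h$, with weight $2n$. Join $h$ to $h'$ and to all $a\in A$ with weight $8n$. There are $O(Cn)$ vertices.

If the query vector has pattern $i$ on a group, let $l=n+1-i$ and fail the edges $\{x_l,x_{l+1}\}$ and $\{y_i,y_{i+1}\}$ of its gadget, where they exist. These are at most $f=2C$ edges in total. Within the gadget, the distance from $h$ to $y_0$ becomes $2n-l+1=n+i$. The distance from $y_0$ to $p_{i'}$ becomes $2n-i'+1$ for $i'\le i$, and infinite for $i'>i$. Routes from $h$ into a gadget via $z$ or $A$ have weight at least $4n$. Hence $p_i$ has distance $3n+1$ from $h$, and all other $p_{i'}$ are farther away.

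It follows that $d(h,a,F)=7n+1$ if $a$ is not orthogonal to the query, and $7n+1<d(h,a,F)\le8n$ otherwise. All other vertices except $h'$ are within distance $4n$ of $h$. The diameter is therefore $8n+\max_a d(h,a,F)$. It exceeds $15n+1$ iff $A$ contains a vector orthogonal to the query, so the oracle would contradict Lemma~\ref{lem:ov}.
\end{proof}

\section{Many Failures}\label{sec:many}

Now $f$ and $\varepsilon$ are arbitrary. Lemma~\ref{lem:algebra} tolerates many failures, but rounding the weights makes it useful only for paths with few edges. Shortcuts reduce the number of edges. However, one failure may invalidate so many shortcuts that no small vertex set covers them. The next lemma allows us to keep almost all invalid shortcuts.

\begin{lemma}\label{lem:shortcuts}
Given an integer $q\ge1$ and $R>0$, one can compute in polynomial time a random weighted graph $H$ on $V$ and a data structure of size $\Ot(qn)$. The latter maps any $Z\subseteq V$ with $|Z|\le q$, in time $\Ot(q^2)$, to a set $X(Z)\supseteq Z$ of size $\Ot(q^2)$. They have the following properties.
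\begin{enumerate}
\item[(a)] For all $Z$ and all $u,v\notin X(Z)$, we always have
$d_{G-Z}(u,v)\le d_{H-X(Z)}(u,v)+O(qR\log^2n)$.
\item[(b)] For each path $P$ in $G$, with probability at least $1/2$, the graph $H$ has a path with the same ends that uses only vertices of $P$, has weight at most $w(P)$, and has $\Ot(1+w(P)/R)$ edges.
\end{enumerate}
\end{lemma}

\subsection{Separators That Survive Failures}

We use the following \emph{packing procedure} with a parameter $0<\mu\le1$. Each vertex has a price $x(v)$, initially $\mu/n$. The \emph{cost} of a path $P$ is $w(P)/R+\sum_{v\in V(P)}x(v)$. The procedure scans a list of \emph{demands}, each of which is a set of paths. If a cheapest path of the current demand has cost at most $1$, it accepts this path and multiplies the prices of its vertices by $1+\mu$. Otherwise, it rejects the demand. For our demands, Dijkstra's algorithm finds a cheapest path.

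\begin{lemma}\label{lem:packing}
Accepted paths have weight at most $R$, and each vertex lies on at most $1+\mu^{-1}\log(n/\mu)$ of them. If $a$ paths are accepted, the final prices sum to at most $\mu(1+a)$. All paths of a rejected demand have final cost greater than $1$.
\end{lemma}

\begin{proof}
When a vertex is used for the $j$-th time, its price $(\mu/n)(1+\mu)^{j-1}$ is at most $1$. Since $(1+\mu)^{1/\mu}\ge2$, this bounds $j$. Each acceptance raises the sum of prices by at most $\mu$. Prices never decrease.
\end{proof}

A \emph{core} in a vertex set $C$ is a set $S\subseteq C$ together with a data structure of size $\Ot(q|C|)$. Given $Z\cap C$ for a set $Z$ of at most $q$ vertices, the data structure outputs in time $\Ot(q|Z\cap C|)$ a set $\bad(S,Z)\subseteq S$ of size at most $b=O(q\log^2n)$. The vertices of $S$ outside $Z\cup\bad(S,Z)$ are \emph{good}. We require that any two good vertices of $S$ have distance at most $2R$ in $G-Z$.

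\begin{lemma}\label{lem:separator}
For every $C\subseteq V$, one can compute in polynomial time $O(\log n)$ disjoint cores in $C$ and a random edge set $E_C$ whose joint removal from $G[C]$ leaves components with at most $|C|/2$ vertices. Each edge $e$ is in $E_C$ with probability $O(\log^2n)\cdot w(e)/R$.
\end{lemma}

\begin{proof}
We maintain a graph $G'$ and a set $T\subseteq V(G')$ of terminals, initially $G[C]$ and $C$. The invariant is that every component of $G'-T$ has at most $|C|/2$ vertices. One round removes a core and some edges from $G'$, and shrinks $T$ by a factor $7/8$. So $T$ is empty after $O(\log n)$ rounds.

Let $\tau=|T|$, and let $\lambda=O(\log n)$, $\lambda\ge1$, be such that the probability in Lemma~\ref{lem:padded} is at most $\lambda\rho$ for graphs with $n+2m$ or fewer vertices. Run the packing procedure with $\mu=1/(16\lambda\tau)$. There is one demand for each unordered pair of distinct terminals, consisting of all paths in $G'$ between them. Each vertex lies on at most $\kappa=O(\tau\log^2n)$ accepted paths, and the prices sum to at most $\mu\tau^2$.

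\emph{The core.} The \emph{partners} of a terminal $u$ are $u$ itself and the terminals whose demand with $u$ was accepted. Let $S$ be the set of terminals with at least $3\tau/4$ partners. Let $\ell(u,z)$ count the accepted paths that end in $u$ and contain $z$. Then $\sum_u\ell(u,z)\le2\kappa$ for each $z$. With $z$ we store the values $\ell(u,z)\ge\tau/(8q)$, of which there are at most $16q\kappa/\tau$.

Define $\bad(S,Z)$ as the set of those $u\in S$ whose stored values over all $z\in Z\cap C$ sum to at least $\tau/8$. It has at most $16q\kappa/\tau=O(q\log^2n)$ elements. For a good vertex $u$, fewer than $\tau/8+q\cdot\tau/(8q)=\tau/4$ of its accepted paths meet $Z$. Thus more than $\tau/2$ terminals are within distance $R$ of $u$ in $G-Z$. Any two good vertices have such a terminal in common, so $S$ is a core.

\emph{The new terminals.} Replace each edge $e=\{u,v\}$ of $G'$ by a path $(u,u_e,v_e,v)$ with lengths $x(u)$, $w(e)/R$, and $x(v)$, using the final prices. Apply Lemma~\ref{lem:padded} to this graph. Let $Y$ contain the vertices $u$ of $G'$ whose ball of radius $x(u)$ meets several parts. Let $E'$ contain the edges $e$ for which $u_e$ and $v_e$ are in different parts. The expected size of $Y$ is at most $\lambda\mu\tau^2=\tau/16$. We resample until $|Y|\le\tau/8$, which has probability at least $1/2$ in each trial. Then $\Pr[e\in E']\le2\lambda w(e)/R$.

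Each component of $G'-Y-E'$ lies in one part. Any two of its vertices are thus joined by a path in $G'$ of subdivided length at most $1$, and the cost of this path is no larger. By Lemma~\ref{lem:packing}, all terminals in a component are partners of each other. If there are at least $3\tau/4$ of them, they all belong to $S$. So every component has fewer than $3\tau/4$ terminals outside $S$.

Let $B$ be the component of $G'-Y-E'$ with more than $|C|/2$ vertices, or $B=\emptyset$ if there is none. We continue with the graph $G'-E'-S$ and the terminals $T'=(Y\cup(T\cap B))\setminus S$. Then $|T'|<7\tau/8$. A component of $G'-E'-S-T'$ avoids $Y$, so it lies in a component of $G'-Y-E'$. If that one is not $B$, it is small enough. If it is $B$, our component also avoids $T$ and the old invariant applies. Finally, $E_C$ is the union of the sets $E'$ over all rounds.
\end{proof}

\subsection{Shortcuts That Survive Failures}

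We now prove Lemma~\ref{lem:shortcuts}. Apply Lemma~\ref{lem:separator} to $V$, and recursively to the vertex set of each remaining component. This gives a tree of \emph{regions} of depth at most $\log n$. Every vertex $v$ belongs to exactly one core. The region that created this core is the \emph{home} of $v$, and the \emph{depth} of $v$ is that of its home. The regions containing $v$ are its home and the ancestors of the home. An edge $e$ is \emph{cut} if it lies in some $E_C$. This has probability $O(\log^3n)\cdot w(e)/R$.

\head{The graph $H$.}
A \emph{$C$-path} is a path in $G$ whose inner vertices lie in $C$. A \emph{$C$-shortcut} between two vertices is an edge whose weight is that of a lightest $C$-path between them; it exists only if there is such a path. The graph $H$ contains $G$. Further, for each region $C$, we treat every pair $(S,S')$ where $S$ is a core of $C$ and $S'$ is a core of $C$ or of an ancestor. These are $O(\log^3n)$ pairs per region.

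If $S\ne S'$, run the packing procedure with $\mu=1$ on
$N=\lfloor(q+2b)(1+\log n)\rfloor+1$
copies of the demand that consists of all $C$-paths from $S$ to $S'$. The pair is \emph{linked} if all copies are accepted, or if $S=S'$.
\begin{itemize}
\item For a linked pair, add all $C$-shortcuts between $S$ and $S'$.
\item For any other pair, draw $\lceil6N\ln n\rceil$ \emph{portals} independently, with probabilities proportional to the final prices. Add all $C$-shortcuts between $S\cup S'$ and these portals.
\end{itemize}
Of parallel edges, we keep a lightest one. In the second case, Lemma~\ref{lem:packing} shows that the prices sum to at most $N$, and that on every $C$-path from $S$ to $S'$ of weight at most $R/2$ they sum to more than $1/2$. Any fixed such path therefore contains a portal with probability at least $1-n^{-3}$.

\head{The set $X(Z)$.}
A region and its cores are \emph{affected} if the region meets $Z$. There are $O(q\log n)$ affected regions, and their ancestors are affected as well. Let $X(Z)$ consist of $Z$, the sets $\bad(S,Z)$ of all affected cores, and all portals drawn for affected regions. Each region has $\Ot(q)$ portals and each vertex lies in $O(\log n)$ regions. This gives the claimed bounds on size, time, and space.

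\head{Proof of (a).}
Write $X=X(Z)$. The original edges in $H-X$, and its shortcuts from unaffected regions, represent paths of the same weight in $G-Z$. A shortcut $\{u,v\}$ in $H-X$ from an affected region belongs to a linked pair $(S,S')$, since the portals were removed. Both of its ends are good. We claim that $d_{G-Z}(u,v)\le5R$. This is clear for $S=S'$. Otherwise, the set $Z\cup\bad(S,Z)\cup\bad(S',Z)$ has at most $q+2b$ vertices, so it misses one of the $N$ accepted paths. That path has weight at most $R$ and joins a good vertex of $S$ to a good vertex of $S'$. The claim follows.

It remains to bound how often we pay $5R$. Let $a=O(q\log^2n)$ be the number of affected cores. For each of them, add to $H-X$ a clique of weight-zero edges on $S\setminus X$. Between the two given vertices, take a shortest path in this graph with as few edges as possible. It contains at most two vertices of each affected core, since otherwise we could go directly from the first to the last. Hence at most $2a$ of its edges are clique edges or shortcuts from affected regions. Replace each of them by a path of weight at most $5R$ in $G-Z$. This adds at most $10aR$ to the weight.

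\head{Proof of (b).}
Let $Q$ be a path without cut edges, and let $C$ be the smallest region containing it. Then $Q$ meets a core of $C$, as otherwise it would lie in a child of $C$. All vertices of $C$ have $C$ or a descendant as their home. We conclude:
\begin{equation}\label{eq:home}
\text{$Q$ lies in the home of each of its vertices of minimum depth.}
\end{equation}
Select the vertices of $Q$ whose depth is smaller than that of all earlier vertices, or smaller than that of all later ones. These are $O(\log n)$ vertices, including both ends. Let $u$ and $v$ be consecutive selected vertices, named so that $u$ is at least as deep as $v$. All vertices between them are at least as deep as $u$. Apply~\eqref{eq:home} to the subpath from $u$ to $v$, once without $v$ and once with it. The first application shows that it is a $C$-path for the home $C$ of $u$. The second shows that the home of $v$ contains $u$, so it is $C$ or an ancestor.

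Thus the cores of $u$ and $v$ were treated as a pair for $C$. If the pair is linked, one shortcut replaces the subpath. If it is not linked and the subpath contains one of its portals, at most two shortcuts replace the subpath. The weight does not increase in either case.

Now consider $P$. Remove its cut edges, as well as the at most $2w(P)/R$ edges on which the weight accumulated along $P$ reaches a new multiple of $R/2$. By Markov's inequality, only $\Ot(w(P)/R)$ edges are removed with probability at least $3/4$. The remaining paths $Q$ have no cut edges and weight less than $R/2$. Given the regions and cores, the at most $n$ subpaths that need a portal all contain one with probability at least $1-n^{-2}\ge3/4$. We replace each $Q$ by $O(\log n)$ shortcuts and put the removed edges back. This completes the proof of Lemma~\ref{lem:shortcuts}.\qed

\subsection{A $(1+\varepsilon)$-approximate $f$-DSO and a $(2+\varepsilon)$-approximate $f$-FDO}

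\begin{proof}[Proof of Theorem~\ref{thm:dso}]
\emph{Preprocessing.} Let $q=2f+2$. For each scale $L$, choose $R=\Theta(\varepsilon L/(q\log^2n))$ such that the additive term in Lemma~\ref{lem:shortcuts}(a) is at most $\varepsilon L$. Let $h=\Ot(q/\varepsilon)$ bound the number of edges in part~(b) for paths of weight at most $L$. Set $\eta=\varepsilon L/(h+2)$ and $K=\lceil L/\eta\rceil+h+2=\Ot(q/\varepsilon^2)$. Build $\Theta(\log n)$ independent \emph{instances} of Lemma~\ref{lem:shortcuts} for this scale.

Each instance $H$ defines a digraph $D$ with vertices $v$, $v^+$, and $v^-$ for all $v\in V$. It contains every edge of $H$ in both directions. For each ordered pair $(a,u)$ of neighbors in $G$, it has arcs $(a^+,u)$ and $(u,a^-)$ with the weight of their edge in $G$. Divide all weights by $\eta$, round them up, and apply Lemma~\ref{lem:algebra} with fresh randomness. We also store the weight matrix of $G$. The total space is $\Ot(qn^2/\varepsilon^2)$.

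\emph{Query.} Let $Z$ consist of $s$, $t$, the failing vertices, and the endpoints of the failing edges. Let $X$ be the union of the sets $X(Z)$ over all instances at all scales, so $|X|=\Ot(q^2)$. We build a graph $\Gamma$ on the non-failing vertices of $X$. It contains all edges of $G-F$ between them. For each instance, we query Lemma~\ref{lem:algebra} with $X$ and $U=\{a^+,a^-\mid a\in X\}$. If it reports a finite value $j$ for $(a^+,b^-)$, where $a$ and $b$ are vertices of $\Gamma$, we add an edge $\{a,b\}$ of weight $\eta j+\varepsilon L$. The answer is $d_\Gamma(s,t)$. The time is $\Ot(|X|^{2.5}K)=\Ot(q^6/\varepsilon^2)$.

\emph{No underestimates.} An added edge $\{a,b\}$ is witnessed by a path $(a^+,u,\dots,v,b^-)$ in $D-X$ of unrounded weight at most $\eta j$. The edges $\{a,u\}$ and $\{v,b\}$ do not fail because $u,v\notin Z$. By Lemma~\ref{lem:shortcuts}(a), the part from $u$ to $v$ can be replaced by a path in $G-Z\subseteq G-F$ that is heavier by at most $\varepsilon L$. Hence $d(a,b,F)\le\eta j+\varepsilon L$.

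\emph{Stretch.} Fix a shortest $s$-$t$-path $P$ in $G-F$. For each subpath $Q$ with at least two edges, consider the scale with $w(Q)\le L<2w(Q)$. W.h.p., one of its instances satisfies Lemma~\ref{lem:shortcuts}(b) for the path formed by the inner vertices of $Q$. By a union bound, this holds for all $O(n^2)$ subpaths at once. It therefore does not matter that $X$ depends on the instances.

Split $P$ at its vertices in $X$, and let $Q$ be a resulting subpath from $a$ to $b$. If $Q$ is a single edge, it belongs to $\Gamma$. Otherwise, its inner vertices avoid $X$, and so does the path provided by part~(b). This gives a path from $a^+$ to $b^-$ in $D-X$ with at most $h+2$ arcs and rounded weight at most $w(Q)/\eta+h+2\le K$. The set $X$ is independent of the randomness in Lemma~\ref{lem:algebra}. So w.h.p.\ $\Gamma$ has an edge $\{a,b\}$ of weight at most $w(Q)+2\varepsilon L\le(1+4\varepsilon)w(Q)$. Summing over $Q$ gives $d_\Gamma(s,t)\le(1+4\varepsilon)w(P)$.
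\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:many}]
Build $\Gamma$ for $Z=V(F)$. The analysis above applies to all pairs in $Z$, and their distances in $\Gamma$ take time $\Ot(q^5)$ to compute. Following~\cite{BCCFKS23}, return $\diam(G)+\max_{x,y\in Z}d_\Gamma(x,y)$, or $\diam(G)$ if $F$ is empty. W.h.p.\ this is at most $(2+4\varepsilon)\diam(G-F)$. Conversely, consider a shortest $s$-$t$-path in $G$. If it avoids $Z$, it survives. Otherwise, let $x$ and $y$ be its first and last vertex in $Z$. The parts before $x$ and after $y$ survive, so $d(s,t,F)\le\diam(G)+d(x,y,F)$.
\end{proof}

\subsection{Lower Bounds on Space and Stretch}

For the space bound, we let the failures select a leaf of a binary tree, as in~\cite{BCR18}. Chaining several copies makes the selected distance dominate the diameter.

\begin{proof}[Proof of Theorem~\ref{thm:lower}(a)]
Let $k=\lceil27/\delta\rceil$, let $N$ be the largest power of two with $4kN\le n$, and put $M=2k\log N$. We encode an arbitrary binary $N\times N$ matrix $A$. A gadget has two complete binary trees with unit weights, one with leaves $u_1,\dots,u_N$ and one with leaves $v_1,\dots,v_N$. It has an edge $\{u_i,v_j\}$ of weight $M$ iff $A_{ij}=1$. An additional hub is joined to all vertices of the gadget with weight $2M$. Chain $k$ copies by identifying the second root of each with the first root of the next. Attach any missing vertices to a root with weight $1$.

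To read $A_{ij}$, fail in every copy the tree edges that branch off the paths from the roots to $u_i$ and $v_j$. These are $2k\log N\le2k\log n$ edges. If $A_{ij}=1$, all roots lie on a path of weight $k(M+2\log N)=(k+1)M$. Every vertex is within distance $4M$ of a root, so the diameter is at most $(k+9)M$.

If $A_{ij}=0$, consider a path between the two roots of a gadget. If it visits the hub, it has weight at least $4M$. Otherwise, it uses an odd number of edges of weight $M$. The first leaves $u_i$ and the last enters $v_j$, so there are at least three. Hence the diameter is at least $3kM>(3-\delta)(k+9)M$. The oracle thus reveals every entry of $A$ and needs $\Omega(N^2)=\Omega(n^2)$ bits. By the one-way communication complexity of the index function, this also holds for oracles that err with probability $1/3$ per query.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}(b)]
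Take a set $A$ as in Lemma~\ref{lem:ov} and let $M=\lceil4/\delta\rceil$. The graph has vertices $g$ and $h$, a vertex for each $a\in A$, and a vertex $p_j$ for each coordinate. Every $p_j$ is joined to $g$ and to $h$ with weight $1$. All other edges have weight $M$. They are a clique on $A\cup\{g\}$, the edge $\{g,h\}$, and the edges $\{a,p_j\}$ with $a_j=1$.

For a query vector $y$, fail $\{h,p_j\}$ if $y_j=0$ and $\{g,p_j\}$ if $y_j=1$. These are $C\log n$ edges. The remaining unit edges form two stars with centers $g$ and $h$. If no member of $A$ is orthogonal to $y$, every $a$ has a neighbor in each star, and the diameter is at most $M+2$. If $a$ is orthogonal to $y$, it has no neighbor in the star of $h$. Then $d(a,h,F)\ge2M>(2-\delta)(M+2)$. The oracle would thus contradict Lemma~\ref{lem:ov}.
\end{proof}

\begin{thebibliography}{99}\small\setlength{\itemsep}{0pt}
\bibitem{AV14} A.~Abboud and V.~Vassilevska Williams. Popular conjectures imply strong lower bounds for dynamic problems. FOCS 2014.
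\bibitem{AAP93} B.~Awerbuch, Y.~Azar, and S.~Plotkin. Throughput-competitive on-line routing. FOCS 1993.
\bibitem{Bar96} Y.~Bartal. Probabilistic approximation of metric spaces and its algorithmic applications. FOCS 1996.
\bibitem{BCR18} S.~Baswana, K.~Choudhary, and L.~Roditty. Fault-tolerant subgraph for single-source reachability: General and optimal. SIAM J.~Comput., 2018.
\bibitem{Ben80} J.~L.~Bentley. Multidimensional divide-and-conquer. Commun.\ ACM, 1980.
\bibitem{BCCFKS23} D.~Bilò, K.~Choudhary, S.~Cohen, T.~Friedrich, S.~Krogmann, and M.~Schirneck. Fault-tolerant ST-diameter oracles. ICALP 2023. arXiv:2305.03697.
\bibitem{BCFS21} D.~Bilò, S.~Cohen, T.~Friedrich, and M.~Schirneck. Space-efficient fault-tolerant diameter oracles. MFCS 2021. arXiv:2107.03485.
\bibitem{BS19} J.~van den Brand and T.~Saranurak. Sensitive distance and reachability oracles for large batch updates. FOCS 2019.
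\bibitem{CCFK17} S.~Chechik, S.~Cohen, A.~Fiat, and H.~Kaplan. $(1+\varepsilon)$-approximate $f$-sensitive distance oracles. SODA 2017.
\bibitem{CLPR12} S.~Chechik, M.~Langberg, D.~Peleg, and L.~Roditty. $f$-sensitivity distance oracles and routing schemes. Algorithmica, 2012.
\bibitem{Coh96} E.~Cohen. Efficient parallel shortest-paths in digraphs with a separator decomposition. J.~Algorithms, 1996.
\bibitem{DG26} K.~Das and M.~Gupta. Approximate single source dual fault tolerant distance oracle. arXiv:2607.02999, 2026.
\bibitem{DG24} D.~Dey and M.~Gupta. Nearly optimal fault tolerant distance oracle. STOC 2024.
\bibitem{DGR21} R.~Duan, Y.~Gu, and H.~Ren. Approximate distance oracles subject to multiple vertex failures. SODA 2021.
\bibitem{DP20} R.~Duan and S.~Pettie. Connectivity oracles for graphs subject to vertex failures. SIAM J.~Comput., 2020.
\bibitem{DR22} R.~Duan and H.~Ren. Maintaining exact distances under multiple edge failures. STOC 2022.
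\bibitem{Fil20} A.~Filtser. Scattering and sparse partitions, and their applications. ICALP 2020.
\bibitem{HLRS26} B.~Haeupler, Y.~Long, A.~Roeyskoe, and T.~Saranurak. A constant-approximation distance labeling scheme under polynomially many edge failures. arXiv:2604.01829, 2026.
\bibitem{HLNV17} M.~Henzinger, A.~Lincoln, S.~Neumann, and V.~Vassilevska Williams. Conditional hardness for sensitivity problems. ITCS 2017.
\bibitem{HKNV26} S.~Hiken, Y.~Kirkpatrick, J.~Nogler, and V.~Vassilevska Williams. The cost of changing edges for diameter computation and more. arXiv:2608.12628, 2026.
\bibitem{JPP25} Y.~Jiang, M.~Parter, and A.~Petruschka. New oracles and labeling schemes for vertex cut queries. arXiv:2501.13596, 2025.
\bibitem{Long26} Y.~Long. Vertex-failure distance oracles and labeling schemes: Compact and constant-approximate. arXiv:2610.02016, 2026.
\bibitem{LS22} Y.~Long and T.~Saranurak. Near-optimal deterministic vertex-failure connectivity oracles. FOCS 2022.
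\bibitem{MN07} M.~Mendel and A.~Naor. Ramsey partitions and proximity data structures. J.~Eur.\ Math.\ Soc., 2007.
\bibitem{MPVX15} G.~L.~Miller, R.~Peng, A.~Vladu, and S.~C.~Xu. Improved parallel algorithms for spanners and hopsets. SPAA 2015.
\bibitem{PP13} M.~Parter and D.~Peleg. Sparse fault-tolerant BFS trees. ESA 2013.
\bibitem{PT07} M.~P\u{a}tra\c{s}cu and M.~Thorup. Planning for fast connectivity updates. FOCS 2007.
\bibitem{San05} P.~Sankowski. Subquadratic algorithm for dynamic shortest distances. COCOON 2005.
\bibitem{TZ05} M.~Thorup and U.~Zwick. Approximate distance oracles. J.~ACM, 2005.
\bibitem{WY13} O.~Weimann and R.~Yuster. Replacement paths and distance sensitivity oracles via fast matrix multiplication. ACM Trans.\ Algorithms, 2013.
\bibitem{Wil05} R.~Williams. A new algorithm for optimal 2-constraint satisfaction and its implications. Theor.\ Comput.\ Sci., 2005.
\end{thebibliography}

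\appendix
\section{Proofs Omitted in Section~\ref{sec:prelims}}\label{app:proofs}

\begin{proof}[Proof of Lemma~\ref{lem:algebra}]
Let $p$ be a prime that is a sufficiently large polynomial in $n$. We compute in the ring $\mathbb F_p[z]/(z^{K+1})$. For each arc $(u,v)$ of weight $j$, set $A_{uv}=\rho_{uv}z^j$ with independent uniform $\rho_{uv}\in\mathbb F_p$. All other entries of $A$ are $0$. For any square matrix $B$ whose entries are divisible by $z$,
\[
(I-B)^{-1}=\sum_{i=0}^{K}B^i=\prod_{i=0}^{\lfloor\log K\rfloor}\big(I+B^{2^i}\big).
\]
We store $M=(I-A)^{-1}$. Given $X$, let $Y$ be its complement. The submatrix $M_{XX}$ is congruent to $I$ modulo $z$, so the formula inverts it. Block inversion gives
\[
(I-A_{YY})^{-1}=M_{YY}-M_{YX}\,M_{XX}^{-1}\,M_{XY}.
\]
The entries of the right side in $U\times U$ take $O(\log(2K))$ products of matrices of dimension at most $k$. Fast matrix and polynomial multiplication give the time bound.

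The entry $(a,b)$ of the left side is a sum over the walks from $a$ to $b$ in $D-X$, in which a walk of weight $j$ contributes to the coefficient of $z^j$. We report the lowest degree with a non-zero coefficient, or $\infty$ if there is none. This is never below $d=d_{D-X}(a,b)$. If $d\le K$, the coefficient of $z^d$ is a non-zero polynomial of degree $O(n)$ in the $\rho_{uv}$, because distinct shortest paths give distinct monomials. By the Schwartz--Zippel lemma, it vanishes with probability $O(n/p)$. A union bound over all pairs finishes the proof.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:ov}]
We may assume $c\ge1$ and $\delta\le1$. Suppose that the data structure exists for every $C$, and consider two sets of $N$ vectors of dimension $O(\log N)$. Split the first set into groups of size $n=\Theta(N^{1/(2c)})$, a power of two. After padding with zeros, the dimension is $C\log n$ for some constant $C$. Build $O(\log N)$ independent data structures for each group, query them with every vector of the second set, and take majorities. The total time is
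$\Ot(Nn^{c-1}+N^2n^{-\delta})=\Ot(N^{2-\delta/(2c)})$.
The exponent does not depend on the dimension, which contradicts OVH.
\end{proof}

\end{document}
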